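\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathcal P}
\newcommand{\DD}{\mathcal D}
\newcommand{\MM}{\mathcal M}
\newcommand{\M}{\mathrm M}
\newcommand{\p}{\mathsf p}
\newcommand{\n}{\mathbf n}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\osc}{\operatorname{osc}}

\title[The bilinear polynomial Carleson operator]{On the boundedness of the bilinear polynomial Carleson operator}
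\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the supremum of the bilinear Hilbert transform over all polynomial modulations of bounded degree, linear terms included, is bounded from $L^{p_1}\times L^{p_2}$ to $L^p$ when $p_1,p_2>2$, and from $L^2\times L^2$ to $L^1$. The consequences include a polynomial Wiener--Wintner theorem for the bilinear ergodic Hilbert transform, a maximal inequality over all strips, and a uniform bound for integrals of Wigner distributions over convex sets.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This work studies the bilinear Hilbert transform (BHT) when its kernel is modulated by a polynomial phase that may be chosen freely at each point.

We first recall where the question comes from. In the linear theory, Rubio de Francia's inequality \cite{RF} controls the square function of disjoint frequency projections, and Carleson's theorem \cite{Car,Fef} controls their supremum over all intervals. Lie \cite{Lie} extended Carleson's theorem to polynomial phases. In the bilinear theory, intervals are replaced by strips $S=\{a<\xi-\eta<b\}$. With $e(y)=e^{2\pi iy}$, the projection on $S$ is
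\[
\pi_S(f,g)(x)=\iint_S\hat f(\xi)\hat g(\eta)e(x(\xi+\eta))\,d\xi\,d\eta=\int f(x+t)g(x-t)\frac{e(-at)-e(-bt)}{2\pi i t}\,dt .
\]
Each $\pi_S$ is bounded by the Lacey--Thiele theorem \cite{LT}. Bernicot bounded the square function for strips of equal width \cite{B1}. For $N$ arbitrary disjoint strips and smooth cutoffs, he recently obtained a bound $N^\epsilon$ near the local $L^2$ range \cite{B2}, and he points there to the harder problems described in \cite{BBLV}. In those problems the strip, or the phase, depends on $x$. They are governed by
\[
\mathcal C_d(f,g)(x)=\sup_{P\in\PP_d}\ \sup_{0<a<b}\big|H^P_{a,b}(f,g)(x)\big|,\qquad H^P_{a,b}(f,g)(x)=\int_{a<|t|<b}f(x+t)g(x-t)e(P(t))\frac{dt}t,
\]
where $\PP_d$ is the space of real polynomials of degree at most $d$.

Lacey \cite{Lacey} bounded $\mathcal C_0$. Christ, Li, Tao and Thiele \cite{CLTT} treated one phase which is polynomial in $(x,t)$. Benea, Bernicot, Lie and Vitturi \cite{BBLV} introduced the operator above and treated the phases $\lambda t^a$ with $a\notin\{1,2\}$. A fully curved variant is in \cite{BHL}, where the linear and quadratic phases are listed as open. The obstacle is that $\mathcal C_d$ is invariant under modulations of degree $d+1$. The recent bounds for the trilinear and triangular Hilbert transforms \cite{O1,O2} involve no supremum over phases, and we do not use them.

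\medskip
Here is our main result. Throughout, $1/p=1/p_1+1/p_2$.

\begin{theorem}\label{thm:main}
Let $d\ge1$. If $2<p_1,p_2\le\infty$ and $p<\infty$, or if $p_1=p_2=2$, then
\[\|\mathcal C_d(f,g)\|_{p}\lesssim_{d,p_1,p_2}\|f\|_{p_1}\|g\|_{p_2}.\]
\end{theorem}

The truncations also have bounded variation, simultaneously for all phases.

\begin{theorem}\label{thm:var}
If $2<p_1,p_2\le\infty$ and $p<\infty$, there is $r=r(d,p_1,p_2)<\infty$ such that
\[\Big\|\sup_{P\in\PP_d}\ \sup_{0<a_0<a_1<\cdots}\Big(\sum_i|H^P_{a_{i-1},a_i}(f,g)|^r\Big)^{1/r}\Big\|_p\lesssim\|f\|_{p_1}\|g\|_{p_2}.\]
\end{theorem}

For $P=0$, see \cite{ZF} for the sharp range $r>2$. By Calder\'on's transference principle, Theorem \ref{thm:var} has the following consequence.

\begin{corollary}
Let $(U^t)$ be a measurable measure-preserving flow on a probability space, and let $f,g\in L^s$ with $s>2$. For almost every $x$, and for every real polynomial $P$, the integral $\int_{a<|t|<b}f(U^tx)g(U^{-t}x)e(P(t))\,dt/t$ converges as $a\to0$ and $b\to\infty$.
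\end{corollary}

The linear analogues are in \cite{LTe,BJT}, and the analogue for bilinear averages is in \cite{AM}.

\begin{corollary}
The operator $\sup_S|\pi_S(f,g)|$, over all strips, is bounded in the range of Theorem \ref{thm:main}. Moreover, let $W(x,\xi)=\int f(x+\frac t2)\overline{g(x-\frac t2)}e(-\xi t)\,dt$ be the Wigner distribution. Then $|\iint_AW|\le C\|f\|_2\|g\|_2$ for every bounded convex $A\subset\R^2$, with $C$ absolute.
\end{corollary}

Indeed, $|\pi_S(f,g)|\le\mathcal C_1(f,g)$, and the integral of $W(x,\cdot)$ over an interval is $\pi_S(f,\bar g)(x)$ for some strip $S$. Flandrin's conjecture that $C=1$ is false \cite{DDL}. The existence of a finite $C$ is the weak form of that conjecture, see \cite{Ler}.

\medskip
The proof has three parts. We call a phase $x\mapsto L_x$ \emph{resonant} if $e(-L_x(t))$ is an average of products $u(x+t)v(x-t)w(x)$ with $u,v$ structured. For such a phase the operator is an average of ordinary BHTs. First, we approximate the linearizing phase by more and more resonant phases, in the spirit of Fefferman's density decomposition \cite{Fef}. Second, we show that $e^\ell$ resonant phases cost only $\ell^C$. Third, we turn this loss into a gain $\ell^{-B}$ when the previous approximation cannot be improved. To do so, we replace $f,g$ by functions built from the phases themselves, and for these functions all but $\ell^{C}$ scales behave like a paraproduct.

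We use the $U^3$ inverse theorem of Green--Tao and Sanders, the standard size lemmas for the BHT, and Lacey's theorem. We also adapt stable lotteries from voting theory \cite{CJMW,JMW}, Chang's lemma with short sums \cite{Chang,Shk,Bloom}, Katz's stopping time for matrix paraproducts \cite{Katz}, and the Kaczmarz iteration.

\subsection*{Notation}
We write $F_x(t)=f(x+t)g(x-t)$, $e_\xi(y)=e(\xi y)$ and $\psi_k=2^{-k}\psi(2^{-k}\cdot)$. The constants $C,c>0$ depend only on $d$. We put $\M_sf=(\M|f|^s)^{1/s}$, with $\M$ the Hardy--Littlewood maximal operator, and $\MM(f,g)(x)=\sup_rr^{-1}\int_{-r}^r|F_x|$. Lacey's theorem \cite{Lacey} says that $\MM$ and $\mathcal C_0$ are bounded for $1<p_1,p_2\le\infty$ and $2/3<p<\infty$.

A family of intervals is \emph{$A$-Carleson} if its members inside any dyadic $Q$ have total length at most $A|Q|$. By the John--Nirenberg inequality, these members overlap more than $\lambda A$ times only on a set of measure $Ce^{-c\lambda}|Q|$. The same holds with weights.

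For $P=\sum c_jt^j$ put $\|P\|_r=\sum_{j\ge1}|c_j|r^j$. Van der Corput's lemma gives $|\int_Ue(P)|\lesssim r\|P\|_r^{-1/d}$ for $P\in\PP_d$ and intervals $U\subset[-r,r]$. With Bessel's inequality this yields, for $\eta\le1/2$:
\begin{itemize}
\item[(B)] If $|G|\le1$, the $P\in\PP_d$ such that $|\int_UGe(-P)|\ge\eta r$ for some interval $U\subset[-r,r]$ are covered by $\eta^{-C}$ balls of radius $\eta$ for $\|\cdot\|_r$.
\end{itemize}

\section{Resonant phases and the single-scale problem}

\begin{definition}
A finite set $\Phi_0$ of functions bounded by $1$ has \emph{rank} at most $D$ if the following holds for each $\eta\le1/2$. One can colour $\R$ with $\eta^{-D}$ colours so that, when $r,r'$ have the same colour, there is an affine function $\lambda$ with
\[|\phi(y+r)-e(\lambda(y))\phi(y+r')|\le\eta\qquad(y\in\R,\ \phi\in\Phi_0).\]
If $q\in\PP_{d+1}$, we call $e(q)\Phi_0$ a \emph{set of atoms} of rank at most $D$.
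\end{definition}

\begin{definition}
A measurable map $x\mapsto L_x\in\PP_d$, defined on a subset of $\R$, is \emph{resonant} of rank at most $D$ if
\begin{equation}\label{gauge}
w(x)e(-L_x(t))=\E_\omega\, u_\omega(x+t)v_\omega(x-t)\qquad(t\in\R),
\end{equation}
where $|w|\ge1/2$ and each $u_\omega,v_\omega$ is an atom of rank at most $D$.
\end{definition}

This class is invariant under translations and dilations. It is also stable under adding $q(x+t)+q'(x-t)$, for $q,q'\in\PP_{d+1}$ whose $t^{d+1}$ terms cancel.

We use the inverse theorem of Green and Tao in its bracket form \cite[Section 10]{GT}, with the bounds of Sanders \cite{San}; see also \cite[Appendix A]{Leng}.

\begin{theorem}\label{thm:U3}
Let $N$ be prime, and let $|\Theta|\le1$ on $\Z/N\Z$ with $\|\Theta\|_{U^3}\ge\epsilon$. There are $m\le\log^C(2/\epsilon)$, numbers $\gamma_i\in N^{-1}\Z\cap(0,1)$ and $\gamma_i'\in[0,1)$, and a real polynomial $q$ of degree at most two, such that
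\[\big|\E_n\Theta(n)\,e\big(q(\{\gamma_1n+\gamma_1'\},\dots,\{\gamma_mn+\gamma_m'\})\big)\big|\ge\exp(-\log^C(2/\epsilon)).\]
\end{theorem}

\begin{proposition}\label{prop:inverse}
Let $f,g$ be supported in an interval $J$, let $E\subset J$, and let $x\mapsto P_x\in\PP_d$ be measurable. Suppose $0<\epsilon<1/2$ and
\[\int_E\Big|\int F_x(t)e(-P_x(t))\,dt\Big|dx>\epsilon|J|\,\|f\|_2\|g\|_2 .\]
Then there is a resonant phase $L$ of rank at most $\log^C(2/\epsilon)$ such that $\|P_x-L_x\|_{|J|}\le1$ on a subset of $E$ of measure at least $\exp(-\log^C(2/\epsilon))|J|$.
\end{proposition}

\begin{proof}
Take $J=[0,1]$ and $\epsilon$ small. After linearization the form has a bounded kernel. By the Riesz--Thorin theorem, and after replacing $\epsilon$ by a power, we may assume that $|f|,|g|\le1$, that $|E|\ge\epsilon$, and that the inner integral has modulus at least $\epsilon$ on $E$.

\emph{Step 1: lowering the degree.} Suppose $P_x=a(x)t^j+jb(x)t^{j-1}+\cdots$ with $j\ge2$. Apply Cauchy--Schwarz twice to remove $f$ and $g$. This leaves an integral in $\theta$, over an interval, with phase
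\[\sum_\pm P_{s\pm\xi}(\theta\pm\eta)-\sum_\pm P_{s\pm\eta}(\theta\pm\xi).\]
By van der Corput's lemma, its nonconstant coefficients are $O(\epsilon^{-C})$ for a set of $(s,\xi,\eta)$ of measure $\epsilon^C$, on which $s\pm\xi,s\pm\eta\in E$. Fix a good $s$, and put $a_\pm(\xi)=a(s+\xi)\pm a(s-\xi)$ and $b_+(\xi)=b(s+\xi)+b(s-\xi)$. The two top coefficients give
\[a_+(\xi)-a_+(\eta)=O(\epsilon^{-C}),\qquad \eta a_-(\xi)-\xi a_-(\eta)+b_+(\xi)-b_+(\eta)=O(\epsilon^{-C}).\]
By Cauchy--Schwarz, these hold at all four corners of a set of rectangles $\{\xi,\xi'\}\times\{\eta,\eta'\}$ of measure $\epsilon^C$. The alternating sum removes $b_+$:
\[(\eta-\eta')(a_-(\xi)-a_-(\xi'))=(\xi-\xi')(a_-(\eta)-a_-(\eta'))+O(\epsilon^{-C}).\]
Fix good $\xi',\eta,\eta'$ with $|\eta-\eta'|\ge\epsilon^C$. Then $a$ is within $\epsilon^{-C}$ of an affine function on a subset of $E$ of measure $\epsilon^C$. By pigeonholing we get $|a(x)-a_1x-a_0|\le\epsilon/100$ on such a subset.

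Take $q(y)=\gamma y^{j+1}+a_0y^j$ and $q'(y)=(-1)^j\gamma y^{j+1}$ with $2(j+1)\gamma=a_1$. Then $q(x+t)+q'(x-t)$ has degree $j$ in $t$ and top coefficient $a_1x+a_0$. Absorb it into $f,g$, and drop the remaining coefficient of $t^j$, which only halves $\epsilon$. By induction we may assume $P_x(t)=\nu(x)t$.

\emph{Step 2: linear phases.} Let $\Theta(y)=\one_J(y)\int h(x)g(2x-y)e(-\nu(x)(y-x))\,dx$, with $|h|\le\one_E$ chosen so that $\int f\Theta\ge\epsilon^2$. Bounding Fourier coefficients by the $U^2$ norm and using Plancherel's theorem in $x$, we have
\[\int\sup_\nu\Big|\int\bar\Theta(x+t)g(x-t)e(-\nu t)\,dt\Big|^4dx\lesssim\|\Theta\|_{U^3}^4\|g\|_{U^3}^4 .\]
Hence $\|\Theta\|_{U^3}\ge\epsilon^C$. Discretize with step $10/N$, for a large prime $N$, and apply Theorem \ref{thm:U3}. The resulting phase is a quadratic polynomial $q$ in the integers $n_0=\lfloor Ny/10\rfloor$ and $n_i=\lfloor\gamma_in_0+\gamma_i'\rfloor$. Let $m$ now be their number. The vector $\n=(n_i)$ is determined by the condition that $z=\alpha y-\n$ lies in a fixed bounded parallelepiped, for some $\alpha\in\R^m$.

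The fractional parts defining the faces are equidistributed, so we may replace the indicator of the parallelepiped by a Lipschitz function. Reduce the coefficients of $q$ modulo $1$. Then $q(\n)=ay^2+by+y\alpha'\cdot\n+q_1(z)$, where $q_1$ has bounded coefficients. So $|\int\Theta u_\kappa|\ge\epsilon_1=\exp(-\log^C(2/\epsilon))$, where
\[u_\kappa(y)=\sum_{\n\in\Z^m}\kappa(\alpha y-\n)\,e(ay^2+by+y\alpha'\cdot\n)\]
and $\kappa$ is bounded, $\epsilon_1^{-C}$-Lipschitz and supported in a cube of side $O(1)$.

Write $2x\alpha=\mathbf p+\sigma$ and $2x\alpha'=\mathbf p'+\theta$, with $\mathbf p,\mathbf p'\in\Z^m$ and $\sigma,\theta\in[0,1)^m$. Put $\nu_0(x)=4ax+2b+\alpha'\cdot\mathbf p+\alpha\cdot\theta$. Compare the term $\n$ at $x+t$ with the term $\mathbf p-\n$ at $x-t$. If $z=\alpha(x+t)-\n$, the second window is evaluated at $\sigma-z$, and the two phases differ modulo $1$ by
\begin{equation}\label{reflect}
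\nu_0(x)t+\gamma(x)-\theta\cdot z,\qquad\gamma(x)=x(\theta\cdot\alpha-\alpha'\cdot\mathbf p).
\end{equation}
Restrict $(\sigma,\theta)$ to a cube of side $\epsilon_1^{C}$ around some $(\sigma_0,\theta_0)$. Then $u_\kappa(x+t)$ is within $\epsilon_1/10$ of $e(\nu_0(x)t+\gamma(x))\tilde u(x-t)$, with $\tilde u$ independent of $x$. By (B) applied to $\tilde ug$, and pigeonholing, $\nu-\nu_0$ is within $1/2$ of a constant on a subset of $E$ of measure $\epsilon_1^{Cm}$.

\emph{Step 3: $\nu_0(x)t$ is resonant on this cube.} Let $\varrho$ be a product of one-dimensional Lipschitz cutoffs, equal to $1$ for $|z_i|\le\frac12-2c/m$ and to $0$ for $|z_i|\ge\frac12-c/m$. Let $u_\omega$ be the function $u_\kappa$ with window $\varrho(z-\omega)e(\theta_0\cdot z)$. Let $\bar v_\omega$ be the one with window $\varrho(\sigma_0-z-\omega)$. Both are bounded by $1$, and only the pairs $(\n,\mathbf p-\n)$ contribute to $u_\omega(x+t)v_\omega(x-t)$.

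Give $\omega$ a Schwartz product density $\mathsf k$ with $\hat{\mathsf k}$ supported in $[-\frac14,\frac14]^m$. By \eqref{reflect} and Poisson summation,
\[\E\,u_\omega(x+t)v_\omega(x-t)=e(\nu_0(x)t+\gamma(x))\,\hat{\mathsf k}(\theta-\theta_0)\,\hat\varrho_x(\theta-\theta_0),\qquad\varrho_x=\varrho\cdot\varrho(\cdot+\sigma_0-\sigma).\]
The product of the last two factors has modulus at least $1/2$. Taking conjugates gives \eqref{gauge}.

Finally, colour $r$ by $(\alpha r,\alpha'r)$ modulo $\Z^{2m}$, with precision $\eta m^{-C}$. Shift the index $\n$, and use $\n=\alpha y-\omega+O(1)$ in the term $r\alpha'\cdot\n$. This shows that $u_\omega,v_\omega$ have rank $O(m\log(2m))$.
\end{proof}

\section{Reduction to model forms}

\subsection{Reduction to a local estimate}
Call a Schwartz function $\psi$ \emph{annular} if $\hat\psi$ is supported in $\{1/2\le|\lambda|\le2\}$. For a finitely supported sequence $h$, put $\Var h=\sum|h_k-h_{k-1}|$. For $K\ge1$ define
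\[\mathcal T_K(f,g)(x)=\sup\Big\{\Big|\sum_kh_k\int F_x(t)e(-P(t))\psi_k(t)\,dt\Big|:\ P\in\PP_d,\ \Var h\le1,\ |h_k|\le1/K\Big\}.\]

\begin{theorem}\label{thm:TK}
For $2<p_1,p_2\le\infty$ and $p<\infty$, we have $\|\mathcal T_K(f,g)\|_p\lesssim K^{-1/3}\|f\|_{p_1}\|g\|_{p_2}$, with a constant controlled by a Schwartz seminorm of $\psi$. If $\sum_k\psi_k(t)=1/t$, then also $\|\mathcal T_1(f,g)\|_1\lesssim\|f\|_2\|g\|_2$.
\end{theorem}

Theorem \ref{thm:main} follows, since sharp and smooth truncations differ by $O(\MM(f,g))$.

For Theorem \ref{thm:var}, note that the first estimate extends to all Schwartz $\psi$ of mean zero, by a Littlewood--Paley decomposition. Split $1/t$ smoothly into $n$ odd pieces in each dyadic shell. Fix $2<s<\min(p_1,p_2)$. A sharp truncation is a sum of pieces up to an error $O(n^{2/s-1}\M_sf\,\M_sg)$. So the supremum of $K^{-1}\sum_i|H^P_{a_i,b_i}|$, over $P$ and over $K$ disjoint annuli, has norm $O(n^{2/s-1}+n^{C'}K^{-1/3})$. For a suitable $n$ this is $O(K^{-c'})$. The $r$-variation is at most a constant times the sum of these suprema with weights $K^{1/r}$, over dyadic $K$. It is therefore bounded for $r>1/c'$.

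We now linearize and consider
\[T(x)=\sum_kh_k(x)\int F_x(t)e(-P_x(t))\psi_k(t)\,dt,\]
where $P_x$ takes finitely many values and finitely many $k$ occur. Call $(x,k)$ \emph{active} if $h_k(x)\ne0$. We say that $(\M_s)$ holds if, for each active $(x,k)$, the averages of $|f|^s$ and $|g|^s$ are $O(1)$ on all intervals that contain $x$ and have length at least $2^k$. Put $\ell_n=2^n$.

\begin{proposition}\label{prop:local}
Suppose that active pairs have $x\in[0,1]$ and $k\le0$, and that $f,g$ are supported in $[-1,2]$.
\begin{itemize}
\item[(i)] Under $(\M_s)$ with $s>2$, we have $\|T\|_q\lesssim_qK^{-1/3}$ for all $q<\infty$.
\item[(ii)] Under $(\M_{19/10})$, if $\sum\psi_k=1/t$, we have
\[\|T\|_1\lesssim1+\sum_n\ell_n^{-2}\big(\|f\one_{1<|f|\le e^{C\ell_n}}\|_2^2+\|g\one_{1<|g|\le e^{C\ell_n}}\|_2^2\big).\]
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:TK} from Proposition \ref{prop:local}]
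Normalize $f,g$. Choose $s<\min(p_1,p_2)$ as in (i) or (ii). Let $\Omega_m=\{(\M_sf)^{p_1}+(\M_sg)^{p_2}>2^m\}$, omitting a term whose exponent is infinite. Let $Q_m(x)$ be the Whitney interval of $\Omega_m$ containing $x$, with length $0$ if $x\notin\Omega_m$. Split $T$ into the ranges $|Q_{m+1}(x)|<2^k\le|Q_m(x)|$.

On each Whitney interval $Q$ of $\Omega_m$, the pair $(2^{-m/p_1}f,2^{-m/p_2}g)$ satisfies $(\M_s)$. By the decay of $\psi$, we may restrict $f,g$ to $3Q$. The error is $O(2^{m/p}/K)$, pointwise in case (i) and on average over $Q$ in case (ii).

In case (i), take $q>p$. Then $\int|T\varphi|\lesssim K^{-1/3}\int\sum_m2^{m/p}\one_{\Omega_m}\M_{q'}\varphi\lesssim K^{-1/3}\|\varphi\|_{p'}$. In case (ii), we have $\sum2^m|\Omega_m|\lesssim1$. The intervals $3Q$ have bounded overlap for each $m$, and a given value of $|f|$ or $|g|$ is counted for $O(\ell_n)$ values of $m$. So the sum converges.
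\end{proof}

\subsection{Choice of the resonant phases}
Fix a dyadic number $r_0$ so small that $\|P_x\|_{r_0}\le1$ for all $x$. A \emph{layer} of rank $\ell$ is a finite family of disjoint dyadic intervals $J\subset[0,1]$, each carrying a resonant phase $L$ of rank at most $\ell$. Its \emph{score} at $x\in J$ is the largest dyadic $r\in[r_0,|J|]$ with $\|P_x-L_x\|_r\le1$. The score is $0$ if there is no such $r$.

\begin{lemma}\label{lem:committee}
For $\ell\ge2$, there are $e^{C\ell}$ layers of rank $\ell$, with best score $r(x)\ge r_0$, and a set $\Omega$ with $|\Omega|\le e^{-\ell^2}$, such that the following holds. For each dyadic $J\subset[0,1]$ and each resonant $L$ of rank at most $\ell$, the score of $(J,L)$ exceeds $r(x)$ on a subset of $J\setminus\Omega$ of measure at most $e^{-\ell}|J|$.
\end{lemma}

\begin{proof}
We follow \cite{CJMW,JMW}. One player chooses a set $S$ of $N$ layers and the other chooses a layer. The payoff is the measure of the set where this layer scores more than all of $S$. Against any finite mixture of layers, $N$ independent samples from that mixture give payoff at most $1/(N+1)$, by symmetry.

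There are finitely many scores, so the payoff is an inner product of bounded vectors in a Hilbert space. The minimax theorem, applied to the weakly compact convex hulls, gives a random $S$ with expected payoff at most $1/N$ against every layer.

Let $\theta(x)$ be the least value such that $S$ scores at most $\theta(x)$ with probability at least $N^{-1/2}$. Some $S$ scores less than $\theta$ only on a set of measure $N^{-1/2}$. Any layer scores more than $\theta$ only on a set of measure $N^{-1/2}$. So no layer beats this $S$ on a set of measure above $2N^{-1/2}\le e^{-2\ell}$, if $N=e^{C\ell}$.

The maximal intervals $J$ on which some $L$ beats $S$ with density above $e^{-\ell}$ form a layer. Their total length is thus at most $e^{-\ell}$. Repeat the construction inside each of them, $\lceil\ell\rceil$ times, and let $\Omega$ be what remains. Finally add the zero phase on $[0,1]$.
\end{proof}

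Apply the lemma with $\ell=\ell_n$ for each $n\ge1$, and call the exceptional sets $\Omega^n$. Let $r_n(x)$ be the best score among all layers chosen up to step $n$. Let $T_n$ be the part of $T$ with
\[e^{3\ell_{n-1}}r_{n-1}(x)<2^k\le e^{3\ell_n}r_n(x),\]
with no lower restriction when $n=1$. Then $T=\sum T_n$.

\subsection{The model forms}
A \emph{model form} is
\[\Lambda(f,g)=\sum_k\int h_k(x)\int F_x(t)e(-L_x(t))\psi_k(t)\,dt\,dx,\qquad\Var h(x)\lesssim1,\]
with $\psi$ annular and finitely many $k$. It has \emph{complexity} $\ell\ge2$ if the active points are partitioned into sets $E_j\subset J_j$ with the following properties. The $J_j\subset[0,1]$ are dyadic and $\sum|J_j|\le e^\ell$. On $E_j$, the phase $L$ is resonant of rank at most $\ell$, and $h_k=0$ for $2^k>|J_j|$.

The form is \emph{non-resonant} if the following holds.
\begin{itemize}
\item[(NR)] Let $J$ be an interval and $L'$ a resonant phase of rank at most $\sqrt\ell$. The set of $x\in J$ such that $\|L_x-L'_x\|_{2^k}\le e^{\sqrt\ell}$, for some active $(x,k)$ with $2^k\le|J|$, has measure at most $e^{-\sqrt\ell}|J|$.
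\end{itemize}
The constants in the next two statements are controlled by Schwartz seminorms of $\psi$.

\begin{proposition}\label{prop:polylog}
\begin{itemize}
\item[(a)] Suppose $\Lambda$ has complexity $\ell$, $|h_k|\le\one_H/K$ with $H\subset[0,1]$, and $(\M_2)$ holds. Then $|\Lambda(f,g)|\lesssim K^{-2/5}(\ell+\log(1/|H|))^C|H|$.
\item[(b)] Suppose $L=0$ and $\int_J|h_k|\le\eta|J|$ whenever $|J|=2^k$. Then $|\Lambda(f,g)|\lesssim\eta^{1/3}\|f\|_2\|g\|_2$.
\end{itemize}
\end{proposition}

\begin{theorem}\label{thm:model}
If $\Lambda$ has complexity $\ell$ and satisfies \textup{(NR)}, then for every $B$,
\[|\Lambda(f,g)|\lesssim_B\ell^{-B}\|f\|_2\|g\|_2+e^{-\ell}\|f\|_\infty\|g\|_\infty .\]
\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop:local} from these two results]
Fix $n$. Let $L_x$ be the phase attaining $r_n(x)$, and let $E_j\subset J_j$ be the corresponding partition. Constant terms of phases, and a unimodular dualizing function, are absorbed into $h$.

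For $2^k\le e^{-\ell_n}r_n$ we have $\|P_x-L_x\|_{2^k}\le2^k/r_n$. So on these scales we may replace $P$ by $L$, with error $O(e^{-\ell_n}\MM(f,g))$, and we obtain a model form of complexity $C\ell_n$. There remain $O(\ell_n)$ \emph{transitional} terms, each with a single scale $k(x)$. The error and each of these terms are $O(1/K)$ under $(\M_2)$. Hence, under $(\M_2)$,
\begin{equation}\label{levela}
\int_H|T_n|\lesssim K^{-2/5}(\ell_n+\log(1/|H|))^C|H| .
\end{equation}
We claim that for any $B,C_1$ and all large $n$, with $\ell=C_1\ell_n$,
\begin{equation}\label{levelb}
\|T_n\|_1\lesssim\ell_n^{-B}\|f\|_2\|g\|_2+e^{-\ell}\|f\|_\infty\|g\|_\infty .
\end{equation}
By \eqref{levela} we may discard $\Omega^{n-1}$. A model form of complexity $O(\ell)$ then satisfies (NR) provided that, for each active $(x,k')$,
\begin{equation}\label{close}
\|P_x-L_x\|_{2^k}\lesssim e^{\ell_{n-1}}\quad\text{for some $k\le k'$ with }2^k>e^{3\ell_{n-1}}r_{n-1}(x).
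\end{equation}
Indeed, a phase $L'$ as in (NR) then has $\|P_x-L_x'\|_{2r_{n-1}}\le1$. We conclude by Lemma \ref{lem:committee}, on $O(1)$ dyadic intervals covering $J\cap[0,1]$. The form obtained above satisfies \eqref{close}, so only the transitional terms remain.

Consider one of them. The polynomial $Y_x=P_x-L_x$ has $\|Y_x\|_{2^{k(x)}}\le e^{C\ell_n}$. Enlarge each $J_j$ inside $[0,1]$, by a factor at most $e^{C\ell_n}$, so that $2^{k(x)}\le|J_j|$. Put $\eta=e^{-C_2\ell}$ with $C_2$ large. For $I$ dyadic, call $(j,I)$ \emph{dense} if $\{x\in E_j\cap I:2^{k(x)}=|I|\}$ has measure at least $\eta|I|$.

The dense pairs have $\sum|I|\le1/\eta$. Split each of their sets into $e^{C\ell_n}$ pieces, on which $x$ is close to a fixed $x_0$ and $Y_x$ is close to a fixed $Y$. On a piece, $P_x$ is within $e^{-\ell_n}$ in $\|\cdot\|_{|I|}$ of the resonant phase $L_x(t)+Y(x+t-x_0)$. Up to $O(e^{-\ell_n}\MM(f,g))$, this gives a model form satisfying \eqref{close}.

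For the other points, fix $\phi$ with $\hat\phi$ smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Write
\[e(-Y_x(2^{k(x)}t))\psi(t)=c(x)\phi(t)+\kappa^x(t),\qquad\int\kappa^x=0 .\]
To treat $\kappa^x$ on $E_j$, first restrict $f,g$ to $e^{2\ell}J_j$, which produces an acceptable error. Then expand $\kappa^x$ by Littlewood--Paley theory and Fourier series. We get translates by $\nu\in\Z$ of fixed annular functions, at the scales $k(x)+m$, with coefficients $O(e^{C\ell_n}2^{-|m|}(1+|\nu|)^{-C'})$. Here $C'$ is a fixed constant, chosen larger than the order of the seminorm in Proposition \ref{prop:polylog}(b). Use \eqref{gauge} and that proposition, with $3\cdot2^{|m|}\eta$ in place of $\eta$. The total over $j$ is at most $e^{C\ell}\eta^{1/3}\|f\|_\infty\|g\|_\infty$, which is acceptable.

By van der Corput's lemma, $|c(x)|\le e^{-c\ell_n}$ when $\|Y_x\|_{2^{k(x)}}>e^{\ell_{n-1}}$. Lacey's theorem handles these $x$. For the others, let $2^{k_j}=|J_j|$ and write
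\[\phi_{k(x)}=\phi_{k_j}+\sum_{k(x)\le k<k_j}(\phi_k-\phi_{k+1}).\]
The sum gives a model form. The first term gives $O(1)$ model forms, since $\phi$ is a finite sum of modulated annular functions and the modulations can be absorbed into $L$. All these forms satisfy \eqref{close}. This proves \eqref{levelb}.

For (i), cut $f,g$ at height $\ell_n^{B'}$ with $B'$ large. Use \eqref{levelb} for the bounded parts. The other parts have local $L^2$ averages $O(\ell_n^{-B'(s/2-1)})$, and we use \eqref{levela} for them. So $\|T_n\|_1\lesssim_B\ell_n^{-B}$ for all $B$. Taking a geometric mean with \eqref{levela} and summing in $n$ gives $\int_H|T|\lesssim_\epsilon K^{-1/3}|H|^{1-\epsilon}$, which proves (i).

For (ii), let $f^0=f\one_{|f|\le1}$ and $f^i=f\one_{2^{i-1}<|f|\le2^i}$, and define $g^i$ in the same way. Then $2^{-i/20}f^i$ satisfies $(\M_2)$, and $\|f^i\|_{3/2}\lesssim2^{-i/4}$. Consider the operator with zero phase at $(f^i,g^{i'})$. Its $L^3$ norm is $O(2^{(i+i')/20})$ by Proposition \ref{prop:polylog}(a). Its $L^{3/4}$ quasi-norm is $O(2^{-(i+i')/4})$ by Lacey's theorem. So its $L^1$ norm is $O(2^{-(i+i')/10})$. The same holds for $\MM$ restricted to the active scales.

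Apply this in each $J_j$, after localizing to $3J_j$, to $u_\omega f^i$ and $v_\omega g^{i'}$. Averaging in $\omega$ gives $\|T_n(f^i,g^{i'})\|_1\lesssim e^{C\ell_n}2^{-(i+i')/10}$. So we may cut $f,g$ at height $e^{C\ell_n}$, with error $e^{-\ell_n}$. Now (ii) follows from \eqref{levelb} with $C_1$ large, and from \eqref{levela} for the first few $n$.
\end{proof}

\section{Control of the sizes and factorization}

\subsection{Tiles and sizes}
Fix an even $\varphi\ge0$ such that $\hat\varphi$ is Gevrey of order two, supported in $[-c_0,c_0]$ and positive inside, with $c_0=10^{-3}$. Thus $\varphi$ decays like $\exp(-c|y|^{1/2})$. Put
\[\varphi_1(y)=e(-\beta y/2)\varphi(y-\tau),\quad\varphi_2(y)=e(\beta y/2)\varphi(y+\tau),\quad\Psi(y,y')=\varphi_1(y)\varphi_2(y')\varphi(\tfrac{y+y'}2).\]
The kernel $\int\Psi(x+t,x-t)\,dx$ is a modulated translate of a fixed function whose Fourier transform is positive on $[-c_0,c_0]$. So every annular $\psi$ is a superposition of these kernels, with finitely many $\beta$ satisfying $1/2\le|\beta|\le2$ and with weights decaying rapidly in $\tau$. We fix $\beta,\tau$. Then $\Lambda$ is the average, over translates of the dyadic grid, of $\sum_k\sum_z\Lambda_{z,k}$. Here $z$ runs over the grid points at scale $2^k$, and
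\[\Lambda_{z,k}(f,g)=\iint h_k(x)F_x(t)e(-L_x(t))\,2^{-k}\Psi\Big(\frac{x+t-z}{2^k},\frac{x-t-z}{2^k}\Big)dt\,dx .\]

Until Subsection \ref{sub:density} we take $L=0$. For $\zeta_0\in[0,1)$, a \emph{tile} $\p$ consists of a dyadic interval $I_\p=[z,z+2^k)$ and a frequency $\zeta_\p\in2^{-k}(\Z+\zeta_0)$. Put
\[\phi_{\p,i}=2^{-k/2}\varphi_i(2^{-k}(\cdot-z))e_{-\zeta_\p}\quad(i=1,2),\qquad\phi_{\p,3}=2^{-k/2}\varphi(2^{-k}(\cdot-z))e_{2\zeta_\p}.\]
With $(f,\phi)=\int f\phi$ and $H_\p=(h_k,\phi_{\p,3})$, Fourier inversion gives
\[\Lambda_{z,k}(f,g)=\int_0^1\sum_{\p:\,I_\p=[z,z+2^k)}|I_\p|^{-1/2}(f,\phi_{\p,1})(g,\phi_{\p,2})H_\p\,d\zeta_0 .\]

A \emph{tree} with top $(Q,\xi)$ is a set of tiles with $I_\p\subseteq Q$ and $|\zeta_\p-\xi|\le10/|I_\p|$. The three positions of a tile are $\zeta_\p\pm\beta/(2|I_\p|)$ and $\zeta_\p$. A position is \emph{lacunary} if it is at distance at least $1/(10|I_\p|)$ from $\xi$; at least two positions are lacunary. The \emph{size} of coefficients $(a_\p)$ in a given position is
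\[\sup_\p|I_\p|^{-1/2}|a_\p|+\sup_{\text{trees}}\Big(|Q|^{-1}\sum_{\p\text{ lacunary}}|a_\p|^2\Big)^{1/2}.\]
We use three standard facts \cite{LT,MS,DT}, whose constants are polynomial in $\tau$.
\begin{itemize}
\item[(F1)] The absolute tile sum over a tree is at most a constant times $|Q|$ times the product of the three sizes.
\item[(F2)] From any finite set of tiles one can remove trees with $\sum|Q|\lesssim\lambda^{-2}\|f\|_2^2$, so that the size of $f$ on the rest is at most $\lambda$.
\item[(F3)] The size of $f$ on a set of tiles is $\lesssim\sup_\p\inf_{I_\p}\M f$.
\end{itemize}

\subsection{Control of the size of \texorpdfstring{$h$}{h}}
We say that $h$ has \emph{density} $\rho\le1$ if $\Var h\lesssim1$ and, for every interval $J$, the points $x\in J$ which are active for some $2^k\le|J|$ have measure $O(\rho|J|)$.

\begin{lemma}\label{lem:heat}
Let $(H_k)$ be a finite sequence of integrable Hilbert-valued functions. Put $S(\cdot,t)=e^{t\partial^2}H_k$ for $4^k\le t<4^{k+1}$. Then
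\[\iint|\partial_yS|^2\one_{|S|\le\sigma}\,dy\,dt\lesssim\sigma\sum_k\|H_k-H_{k-1}\|_1 .\]
\end{lemma}

\begin{proof}
The function $\Gamma(s)=\sqrt{\sigma^2+|s|^2}-\sigma$ is convex and $1$-Lipschitz, and its Hessian is $\gtrsim1/\sigma$ for $|s|\le\sigma$. The integral $\int\Gamma(S)\,dy$ starts and ends at $0$. It jumps by at most $\|H_k-H_{k-1}\|_1$ at $t=4^k$. Between jumps, its derivative is $-\int\Gamma''(S)[\partial_yS,\partial_yS]\,dy$.
\end{proof}

Let $h$ have density $\rho$, and let $0<\sigma\le2$. A pair $(J,\zeta)$, with $J$ dyadic of length $2^k$, is \emph{large} if $|\int_Jh_ke_\zeta|\ge\sigma\rho|J|$. Put $\mathsf m=\lceil C\log(4/\sigma\rho)\rceil$ and $N=\lceil C\sigma^{-2}\mathsf m\rceil$. The \emph{span} of a set of numbers consists of all $s/j$, where $1\le j\le2\mathsf m$ and $s$ is a signed sum of at most $2\mathsf m$ of these numbers.

\begin{lemma}\label{lem:chang}
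Fix a dyadic $Q$ and a set of scales. There is an $O(N)$-Carleson family of intervals $J\subseteq Q$, each carrying the span $\Xi_J$ of at most $N$ numbers, with the following property. If $(J',\zeta)$ is large at one of these scales and $J'\subseteq Q$, then $J'\subseteq J$ and $\dist(\zeta,\Xi_J)\le N^{2\mathsf m}/|J'|$ for some $J$ in the family.
\end{lemma}

\begin{proof}
Start with $(Q,\{0\})$ and proceed from large intervals to small ones. Select a large pair $(J,\zeta)$ if fewer than $N$ pairs have been selected on intervals containing $J$, and $\zeta$ is farther than $N^{2\mathsf m}/|J|$ from the span of their frequencies. Let $\Xi_J$ be the new span.

Add dummy pairs, on tiny intervals and with huge frequencies, so that each point lies under exactly $N$ pairs. Let $X_a=\sum\epsilon_J\one_Je_\zeta$, summed over the pairs of generation $a$, with $|\epsilon_J|=1$. Then $|X_a|=1$ on $Q$.

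Consider a monomial of degree $2\mathsf m$ in the $X_a$ and $\bar X_a$ which is not identically $1$ for formal reasons. Integrate it on each interval of the last generation with nonzero net exponent. Its mean on $Q$ is then at most $N^{-2\mathsf m}$. Hence $G_n=\sum_{a\le n}X_a$ satisfies $\|G_n\|_{2\mathsf m}\lesssim(\mathsf mN)^{1/2}|Q|^{1/2\mathsf m}$.

Choose the $\epsilon_J$ suitably, and use Abel summation and H\"older's inequality. Since $\mathsf m\ge\log(N/\rho)$, the true pairs satisfy
\[\sigma\rho\sum|J|\lesssim\int_{\text{active points}}\max_{n\le N}|G_n|\lesssim\rho|Q|(\mathsf mN)^{1/2}.\]
So generation $N$ is reached on a set of measure at most $|Q|/2$. We restart the construction on its intervals.
\end{proof}

Call a tile of scale $2^k$ \emph{marked} if there is a large pair $(J,\zeta)$ of the same scale with
\[\dist(J,I_\p)\le r_\sigma2^k,\qquad|\zeta-2\zeta_\p|\le100\sigma^{-1}2^{-k},\qquad\text{where } r_\sigma=10+\log^4(2/\sigma).\]

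\begin{lemma}\label{lem:size}
\begin{itemize}
\item[(a)] The size of $(H_\p)$ on the unmarked tiles is $O(\sigma^{1/2}\rho)$. On all tiles it is $O(\rho)$.
\item[(b)] From the tiles with $I_\p\subseteq Q$ one can remove trees whose tops have total length at most $\exp(C\log^2(4/\sigma\rho))|Q|$, so that the remaining size is $O(\sigma^{1/2}\rho)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $\p$ be unmarked, in a tree with top $(Q,\xi)$. Take a Gevrey bump of width $2^k$, normalized in $L^1$ and centred within $r_\sigma2^k/2$ of $I_\p$. Expand it in exponentials on each dyadic interval of length $2^k$. This shows that its integral against $h_ke_{2\xi}$, over any union of such intervals, is $O(\sigma\rho)$. In particular $|H_\p|\lesssim\sigma\rho|I_\p|^{1/2}$.

The part of $h$ outside $3Q$ contributes $O(\rho|I_\p|^{1/2}\min(\sigma,|I_\p|/|Q|))$ to $H_\p$, which is acceptable. For the rest, apply Lemma \ref{lem:heat} to $H_k=h_ke_{2\xi}\one_{3Q}\one_{2^k\le|Q|}$. This sequence has total variation $O(\rho|Q|)$ in $L^1$, and $|S|\lesssim\rho$. If the third position is lacunary, the wave packet factors through $\partial e^{t\partial^2}$, so
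\[|H_\p|^2\lesssim\int_{4^k}^{4^{k+1}}\!\!\int|\partial_yS|^2\exp\big(-c(\dist(y,I_\p)/2^k)^{1/2}\big)\,dy\,dt .\]
Within $r_\sigma2^k/2$ of $I_\p$ we have $|S|\lesssim\sigma\rho$. Farther away, the square root of the weight is $O(\sigma)$. Lemma \ref{lem:heat}, with thresholds $C\sigma\rho$ and $C\rho$, gives $\sum|H_\p|^2\lesssim\sigma\rho^2|Q|$. For $\sigma$ of order $1$ this argument uses only the density, so it applies to all tiles.

(b) Let $M_0=\exp(C\log^2(4/\sigma\rho))$. Apply Lemma \ref{lem:chang} to $O(r_\sigma)$ translates of $Q$. The marked tiles are then covered by sets
\[\{\p:\ I_\p\subset M_0J,\ |I_\p|\le|J|,\ |\zeta_\p-\xi|\le M_0/|I_\p|\},\qquad\sum|J|\le M_0|Q| .\]
In each set, the tiles with $|\zeta_\p-\xi|\le10/|I_\p|$ form $O(M_0)$ trees. The others satisfy $\sum|H_\p|^2\le M_0^C|J|$. This follows from the argument in (a), with the heat time adapted to the frequency offset. Among these tiles, greedily remove trees with top $Q'$ and $\sum|H_\p|^2\ge\sigma\rho^2|Q'|$.
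\end{proof}

\subsection{Factorization}

\begin{proposition}\label{prop:factor}
Suppose $(H_\p)$ has size at most $s\lesssim\rho$ on a set of tiles. Then we can write $|I_\p|^{-1/2}H_\p=\alpha_{\p,1}\alpha_{\p,2}$ on this set, with
\[\sum_\p|\alpha_{\p,i}|^2|(f,\phi_{\p,i})|^2\lesssim(1+|\tau|)^Cs\log^5(2+1/s)\,\|f\|_2^2\qquad(i=1,2).\]
\end{proposition}

\begin{proof}
By compactness we may assume the set is finite. We first bound the absolute tile sum for $\|f\|_2=\|g\|_2=1$. Let $\Omega_m=\{\M_{3/2}f+\M_{3/2}g>2^m\}$, and consider the tiles with $I_\p\subset\Omega_m$ and $I_\p\not\subset\Omega_{m+1}$.

By (F3), for $b\ge0$, the parts of $f$ where $|f|\le2^{m-b}$ or $|f|>2^{m+2b}$ have size $O(2^{m-b})$ on these tiles. The same holds for $g$. Apply (F2) to the middle parts. We reach size $O(2^{m-b})$ by removing trees of total length $\mu_{m,b}$, where $\sum_m4^{m-b}\mu_{m,b}\lesssim1+b$.

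By Lemma \ref{lem:size}(b), we reach size $O(2^{-j}\rho)$ for $h$ by removing trees of total length $M_j|\Omega_m|$, where $\log M_j\lesssim(j+\log(4/\rho))^2$. Sort the tiles by the first $b$ and the first $j$ at which they are removed. By (F1), the sum is at most a constant times
\[\sum_{m,b,j}\min(s,2^{-j}\rho)\,4^{m-b}\min(\mu_{m,b},M_j|\Omega_m|)\lesssim\sum_j\min(s,2^{-j}\rho)\log^2M_j\lesssim s\log^5(2+1/s).\]

Gaussian randomization extends this bound to $\ell^2$-valued $f,g$. Now consider
\[\sum_\p|I_\p|^{-1/2}|H_\p|\big(w_\p\|(f,\phi_{\p,1})\|^2+w_\p^{-1}\|(g,\phi_{\p,2})\|^2\big).\]
It is convex in the positive weights $w$, and affine in the covariance operators of $f$ and $g$. The minimax theorem gives one $w$ that works for all $f,g$.
\end{proof}

\subsection{Splitting by density}\label{sub:density}
Let $\Lambda$ have complexity $\ell$, and fix a dyadic $\rho_0<1$. For dyadic $\rho\in(\rho_0,1]$, consider the maximal dyadic $J\subseteq J_j$ in which $E_j$ has density at least $\rho$. For $\rho=\rho_0$, take $J=J_j$. The \emph{piece} with top $J$ is $h_k$ restricted to $x\in E_j\cap J$ and $2^k\le|J|$. We omit the pairs $(x,k)$ whose dyadic interval of length $2^k$ lies in a top of $E_j$ for $2\rho$.

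These pieces add up to $h$, and each has density $\rho$. For fixed $\rho>\rho_0$, the sets $E_j\cap J$ are disjoint and have measure at least $\rho|J|$. So the tops, with weight $\rho$, form a $1$-Carleson family.

On a piece, \eqref{gauge} reduces us to $L=0$, with $u_\omega f,v_\omega g,h/w$ in place of $f,g,h$. If $|h_k|\le1/K$, there are no large pairs for $\sigma=C/K$. Restrict $f,g$ to $3J$, the rest being handled by the decay of $\Psi$. Under $(\M_2)$, Lemma \ref{lem:size} and Proposition \ref{prop:factor} then show that a piece, summed over any set of $(z,k)$, contributes at most
\begin{equation}\label{piece}
C(1+|\tau|)^CK^{-1/2}\rho\log^5(2K/\rho)\,|J| .
\end{equation}
Summing, with $\rho_0\approx e^{-\ell}|H|$, proves Proposition \ref{prop:polylog}(a). Part (b) is the case $\rho=1$ and $\sigma=C\eta$ of Lemma \ref{lem:size}(a) and Proposition \ref{prop:factor}.

\section{The estimate for structured inputs}

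From now on $\ell$ is large, $|\tau|\le\ell$, and
\[M=e^{\ell^2},\qquad\Delta=\lceil\ell^3\rceil,\qquad\eps=e^{-\ell^4},\qquad R\approx\ell^{10}\text{ is a power of }2 .\]
Fix a dyadic grid and a residue class of scales $k\le0$ modulo $\Delta$. Let $\DD$ be the finite tree of intervals of length $R2^k$, for these $k$, which descend from the longest ones meeting $[0,1]$. Each interval has $2^\Delta$ children.

For $I\in\DD$ of length $R2^k$ and centre $z_I$, put $\Lambda_I=\Lambda_{z_I,k}$ and $w_I(x)=\exp(-c|2^{-k}(x-z_I)|^{1/2})$. Outside $I$, all windows centred at $z_I$ are smaller than any fixed power of $\eps$.

\subsection{Systems}
Let $\Phi(I)$, $I\in\DD$, be sets of at most $M$ atoms which increase as $I$ decreases. Let $V(I)=\mathbb C^{\Phi(I)}$. To a $V(I)$-valued function $a$ we associate
\[a^\flat(y)=\sum_\phi a_\phi(y)\phi(y),\qquad\|a\|^2=\int|a^\flat|^2+|a|_{\ell^2}^2 .\]
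For a constant $u\in V(I)$, the function $u^\flat$ is defined on all of $\R$, and we put $\|u\|_I=\|u\one_I\|$.

A \emph{system} is a family of $V(I)$-valued functions $a_I$, supported in $I$ and constant on its children, such that for some numbers $c_I$,
\[\Big\|\sum_{I\in\mathcal A}a_I\Big\|^2\le\sum_{I\in\mathcal A}c_I^2\qquad\text{for all }\mathcal A\subset\DD .\]
Its \emph{energy} is $\sum c_I^2$. Let $u_I\in V(I)$ be the value of $\sum_{J\supsetneq I}a_J$ on $I$. If $\kappa_I\ge0$ and $\sum_{I\ni y}\kappa_I\le\eta$ for all $y$, then
\begin{equation}\label{stop}
\sum_I\kappa_I\Big\|\sum_{J\in\mathcal A,\,J\supsetneq I}a_J\Big\|_I^2\le\eta\sum_{J\in\mathcal A}c_J^2 .
\end{equation}
Indeed, this follows from the definition when $\kappa$ is the indicator of a disjoint family and $\eta=1$. A general $\kappa$ is an integral over $[0,\eta]$ of such indicators.

\begin{lemma}\label{lem:embed}
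Let $q_I$ be seminorms on $V(I)$ with $\sum_{I\subseteq Q}q_I(u)^2\le\|u\|_Q^2$ for all $Q\in\DD$ and $u\in V(Q)$. Then $\sum q_I(u_I)^2\lesssim\log^2M$ for every system of energy at most $1$.
\end{lemma}

\begin{proof}
Put $\beta_I=\sum_{\phi\in\Phi(I)}q_I(\phi)^2$. Then $q_I(u)^2\le\beta_I\|u\|_I^2/|I|$ and $\sum_{I\subseteq Q}\beta_I\le2M|Q|$. Let $n(I)=\lfloor\sum_{J\supseteq I}\beta_J/|J|\rfloor$. We split $u_I=\sum_{J\supsetneq I}a_J$ according to $n(J)$.

The terms with $n(J)=n(I)$ contribute at most $1$. This follows from \eqref{stop}, since the weights $\beta_I/|I|$ of the non-maximal intervals with a given $n$ add up to less than $1$ along each chain.

Let $B_-,B_+$ be adjacent ranges of integers, and take the terms with $n(J)\in B_-$ and $n(I)\in B_+$. Apply the hypothesis on the maximal $Q$ with $n(Q)\in B_+$, and then \eqref{stop}. These terms contribute at most $\sum_{n(J)\in B_-}c_J^2$. Cut the integers into dyadic blocks of length about $M^2$. All pairs $n(J)<n(I)$ in the same or adjacent blocks are covered by $O(\log M)$ families of disjoint such ranges.

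Finally, let $n(J)$ lie in a block $B$, and let $n(I)$ lie $m+1\ge2$ blocks later. Let $Q\supseteq I$ be maximal with $n(Q)>\max B$. By the John--Nirenberg inequality, the $\beta_I$ for these $I$ add up to $O(Me^{-cmM}|Q|)\lesssim2^{-m}|Q|$. By \eqref{stop}, these terms contribute $O(2^{-m})$.
\end{proof}

\subsection{Most scales are stable}

\begin{lemma}\label{lem:stable}
Let $\Phi,\Phi'$ be sets of atoms of rank at most $D$, and let $\eta\le1/2$. Fix a compact range of lengths. For $\phi\in\Phi$ and $\phi'\in\Phi'$, put $G_x(t)=\phi(x+t)\phi'(x-t)$. There is a set $\mathcal E$ of $O(D\log(1/\eta))$ numbers such that the following holds for each $[a,b]$ in this range which misses $\mathcal E$.
\begin{itemize}
\item[(i)] Let $\phi_1,\phi_2$ be both in $\Phi$ or both in $\Phi'$. The averages of $\phi_1\bar\phi_2$ over intervals of length at least $a/\eta^2$, inside an interval of length $b$, agree up to $O(\eta)$.
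\item[(ii)] One of two alternatives holds. Either $|\int_UG_xe(-P)|\le\eta|U|$ for all $x,\phi,\phi'$, all $P\in\PP_d$, and all intervals $U\subset[-|U|/\eta,|U|/\eta]$ with $|U|\in[a,b]$. Or there are $S_x\in\PP_d$ such that each $|r|\le b$ is within $3a$ of some $r'$ for which $\tilde G_x=G_xe(-S_x)$ satisfies
\[\tilde G_x(t+r')=c_x\tilde G_x(t)+O(\eta)\qquad(|t|\le b),\]
with $|c_x|=1$ independent of $\phi,\phi'$.
\end{itemize}
For one given $x$ and $L\in\PP_d$, statement \textup{(ii)} holds with only $P=L$, and with $S_x=L$ and $c_x=1$, for a set $\mathcal E$ depending on $x,L$.
\end{lemma}

\begin{proof}
Suppose $[-X,X]$ is coloured with $\mathcal N$ colours. Let $\mathcal R$ be the set of differences of points of the same colour. Let $s_0$ be the least length considered. Given $s_i$, put $b_i=\inf\{|t|:\dist(t,\mathcal R)>s_i\}$. If $b_i\le X/10$, choose such a $t_{i+1}$ with $|t_{i+1}|\le2b_i$, and put $s_{i+1}=s_i+|t_{i+1}|\le3b_i$.

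The subset sums of the $t_i$ have distinct colours, so there are at most $\log_2\mathcal N$ steps. If $b\le X/10$ and $[a,b]$ contains no $b_i$, then each $|r|\le b$ is within $3a$ of $\mathcal R$. For (i), apply this to the colourings in the definition of rank. The modulations cancel in $\phi_1\bar\phi_2$.

For (ii), let $U_*$ be an interval of nearly maximal length on which the first alternative fails, with data $x_*,P_*$. Put $X=20|U_*|/\eta$ and place $X/10$ in $\mathcal E$. Above this length the first alternative holds. Let $e(q),e(q')$ be the polynomial factors of $\Phi,\Phi'$. Put
\[\Pi_x(t)=q(x+t)+q'(x-t),\qquad S_x=P_*+\Pi_x-\Pi_{x_*}.\]
The top terms cancel, so $S_x\in\PP_d$.

Colour $r\in[-X,X]$ by the colours of $r$ for $\Phi$ and of $-r$ for $\Phi'$, with precision $c\eta$. Fix a base point $r_0$ in each class. For $r$ in that class,
\[\tilde G_x(t+r)=c_x(r)e(\lambda_r(t))\tilde G_x(t+r_0)+O(c\eta),\]
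where $\lambda_r\in\PP_d$ is independent of $x,\phi,\phi'$. For the data defining $U_*$, the function $\tilde G_{x_*}(\cdot+r_0)e(\lambda_r)$ thus has average at least $\eta/2$ on $U_*-r$. By (B), the $\lambda_r$ lie in $\eta^{-C}$ balls of radius $\eta$ for $\|\cdot\|_{2X}$. Refine the colouring accordingly and apply the first paragraph.

For the last statement, define $U_*$ using only $x$ and $L$, and refine the colouring also by $c_x(r)$.
\end{proof}

\subsection{The gain}
Suppose now that $\Lambda$ satisfies (NR). Put $\delta=\exp(-\ell^{c})$ with $c$ small. Proposition \ref{prop:inverse} gives, for $|J|\ge2^k$ and $f,g$ supported in $J$,
\begin{equation}\label{single}
\int_J|h_k(x)|\Big|\int F_x(t)e(-L_x(t))\,dt\Big|dx\lesssim\delta|J|\,\|f\|_2\|g\|_2 .
\end{equation}

\begin{proposition}\label{prop:structured}
Let $(a_I)$ and $(b_I)$ be systems of energy at most $1$, with atom sets $\Phi(I)$ and $\Phi'(I)$. Suppose these sets have rank at most $D$ and change at most $D$ times along each chain, where $D\ge\ell$. Define $u_I$ and $v_I$ from these systems as above. Then
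\[\sum_I|\Lambda_I(u_I^\flat+a_I^\flat,\,v_I^\flat+b_I^\flat)|\lesssim\delta^{1/8}D^C .\]
\end{proposition}

\begin{proof}
We drop the symbol $\flat$. Let $q_I(u)=\sup|\Lambda_I(u,b)|$, over the $V'(I)$-valued functions $b$ on $I$ which are constant on its children and satisfy $\|b\|\le1$. By \eqref{single}, $\Lambda_I$ has norm $O(R\delta)$ on $L^2(I)\times L^2(I)$. Since the tails are negligible,
\begin{equation}\label{T0}
q_I(u)\lesssim R\delta\|u\|_I,\qquad|\Lambda_I(u,v)|\lesssim R\delta\|u\|_I\|v\|_I .
\end{equation}

\emph{Boxes.} For each pair $(\Phi,\Phi')$ that occurs, apply Lemma \ref{lem:stable} with $\eta=\eps$. Call $I$ \emph{stable} if $[\eps^4|I|,|I|/\eps]$ misses $\mathcal E$. A \emph{box} is either one unstable interval, or a maximal connected set of stable intervals with the same pair. The tops of the boxes overlap at most $D^C$ times.

We claim that there are $\kappa_I\ge0$ with the following properties. Let $Q$ lie in a box, let $u\in V(Q)$ and $v\in V'(Q)$, and let $I\subseteq Q$ run over that box. Then
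\begin{gather}
|\Lambda_I(u,v)|\le\kappa_I\|u\|_I\|v\|_I,\qquad\sum\kappa_I|I|\le D^C|Q|,\label{T1}\\
\sum|\Lambda_I(u,v)|\le\delta^{1/2}D^C\|u\|_Q\|v\|_Q,\label{T2}\\
\sum q_I(u)^2\le\delta D^C\|u\|_Q^2 .\label{T3}
\end{gather}
For an unstable interval this follows from \eqref{T0}. So consider a stable box. Put $|u|^2=\|u\|_Q^2/|Q|$, and similarly for $v$. By Lemma \ref{lem:stable}(i), this Hilbert norm is comparable to the same quantity for any interval of length at least $\eps^2|I|$ within $|Q|/4\eps$ of $Q$. Normalize $|u|=|v|=1$, and write $F_x(t)=u(x+t)v(x-t)$.

\emph{Proof of \eqref{T1}.} Let $\osc_k(x)$ be the supremum of $|\int G_xe(-L_x)\omega_k|$, over $\phi,\phi'$ and over integrable $\omega$ of mean zero with $\int(1+|t|)^2|d\omega|\le1$. Approximate $\omega$ by a step function with steps $\eta^{1/2}$ on $|t|\le\eta^{-1/2}$. The last part of Lemma \ref{lem:stable} shows that $\osc_k(x)\lesssim\eta^{1/2}$ for all but $O(D\log^2(1/\eta))$ values of $k$. So $o_k=\min(1,\osc_k/\eps)$ satisfies
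\begin{equation}\label{osc}
\sum_ko_k(x)^{1/2}\le D^C\qquad\text{for every }x .
\end{equation}
The kernel of $\Lambda_I$ has mean zero in $t$. Hence \eqref{T1} holds with $\kappa_I=\ell^C|I|^{-1}\int w_Io_k$.

\emph{Proof of \eqref{T2}.} For $x\in I$ with $(x,k)$ active, let $X_I(x)=\int F_xe(-L_x)\omega$, where $\omega(t)$ is the product of the windows $\varphi_1,\varphi_2$ in $\Lambda_I$, times $2^{-k}$. Then $|X_I|\lesssim1$. By \eqref{osc}, it suffices to show that $\sup_I|X_I(x)|\le\delta$ outside a subset of $Q$ of measure $\delta|Q|$.

Suppose $|X_I(x)|>\delta$. Then the second alternative of Lemma \ref{lem:stable}(ii) holds. Put $\tilde F=F_xe(-S_x)$ and $Z=L_x-S_x$. Integrating by parts, $\tilde F$ correlates with $e(Z)$ on a subinterval of $[-|I|,|I|]$. So it also correlates with $e(Z(\cdot-r'))$ on a translate, for an $O(\eps|I|)$-dense set of $|r'|\le|I|$. Apply (B) to $\tilde F/M$ and compare two distant values of $r'$. The nonlinear part of $Z$ then has $\|\cdot\|_{|I|}\le M^C$.

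Let $\nu$ be the linear coefficient of $Z$, and let $\chi$ be a probability bump of width $\eps|I|$. Put $X(s)=\int\tilde F(s+t)e(-\nu t)\chi(t)\,dt$. Then $|X|\lesssim1$, and up to errors $O(\eps^{1/2})$,
\[X_I(x)=\int Xe(-Z)\omega,\qquad X(s+r)=c(r)X(s)\quad(|s|,|r|\le10|Q|),\]
with $|c(r)|=1$. Hence $|X(0)|\gtrsim\delta$, and the continuous argument of $X/X(0)$ is additive up to $O(\eps^{1/3})$. An almost additive continuous function on an interval is almost linear. So $X(s)=X(0)e(\mu s)+O(\eps^{1/3})$ for some $\mu=\mu(x)$.

Van der Corput's lemma now gives $\|Z-\mu t\|_{2^k}\le\delta^{-C}$. Integrating $Xe_{-\mu}$ gives
\[\Big|\int(u\one_{3Q})(x+t)\,(v\one_{3Q})(x-t)\,e(-S_x(t)-\mu t)\,dt\Big|\gtrsim\delta|Q| .\]
Suppose this happens on a set of measure $\delta|Q|$. Then Proposition \ref{prop:inverse} gives a resonant phase close to $S_x+\mu(x)t$ at scale $|Q|$. This phase is within $\delta^{-C}+1$ of $L_x$ at an active scale, which contradicts (NR).

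\emph{Proof of \eqref{T3}.} Fix a smooth bump $\theta$ on $[-1,1]$ with integral $1$. Define a linear functional on $V'(Q)$ by
\[H_k(x)(v)=\one_{3Q}(x)h_k(x)\int u(x+t)v(x-t)e(-L_x(t))\theta_k(t)\,dt\]
for $k$ between the extreme scales of the box below $Q$, and put $H_k=0$ otherwise. By \eqref{osc}, $\sum\|H_k-H_{k-1}\|_1\le D^C|Q|$. By \eqref{single}, after expanding $\theta$ in exponentials, the function $S$ of Lemma \ref{lem:heat} satisfies $|S|\lesssim\delta$. So $\iint|\partial_yS|^2\lesssim\delta D^C|Q|$.

For $\|b\|\le1$, let $\omega_I(x)\in V'(Q)$ be the integral in $t$ of the coefficient vector $b(x-t)$ against the kernel $2^{-k}\Psi$ of $\Lambda_I$. Subtracting the corresponding multiple of $\theta_k$ and using the definition of $o_k$, we get
\[\Lambda_I(u,b)=\int H_k(x)(\omega_I(x))\,dx+O\big(\ell^C\kappa_I\|u\|_I\big)+O\big(\eps|I|^{3/2}/|Q|\big).\]
The last term accounts for $x\notin3Q$. The function $\omega_I$ has frequencies in $2^{-k}(-\beta+[-3c_0,3c_0])$, so it factors through $\partial e^{t\partial^2}$. The square of the main term is therefore at most $\ell^C\int_{4^k}^{4^{k+1}}\!\int|\partial_yS|^2w_I$, which we can sum over $I$. When the second term dominates, \eqref{T0} gives $q_I(u)^2\le\delta\ell^C\kappa_I\|u\|_I^2$, which we sum by \eqref{T1}.

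\emph{Conclusion.} The terms $\Lambda_I(a_I,b_I)$ contribute $O(R\delta)$. Sum \eqref{T3} over the boxes and apply Lemma \ref{lem:embed}. This gives $\sum q_I(u_I)^2\le\delta D^C$, which handles $\Lambda_I(u_I,b_I)$. The terms $\Lambda_I(a_I,v_I)$ are symmetric.

For $\Lambda_I(u_I,v_I)$, put $\eta=\delta^{1/4}$. Cut each box into connected blocks on which $\lfloor\eta^{-1}\sum_{J\supseteq I}\kappa_J\rfloor$ is constant. Let $Q(I)$ be the top of the block of $I$. By \eqref{stop} in each block,
\[\sum\kappa_I\|u_I-u_{Q(I)}\|_I^2\le\eta .\]
By \eqref{T1}, the block tops in a box are $D^C/\eta$-Carleson. So Lemma \ref{lem:embed} gives
\[\sum\kappa_I\|u_I\|_I^2\le D^C,\qquad\sum_{\text{block tops }Q}\|u_Q\|_Q^2\le D^C/\eta .\]
The same bounds hold for $v$. By \eqref{T1}, replacing $u_I,v_I$ by $u_{Q(I)},v_{Q(I)}$ costs $\eta^{1/2}D^C$. By \eqref{T2}, the resulting sum is at most $\delta^{1/2}D^C/\eta$.
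\end{proof}

\section{Boundedness of the model forms}

We prove Theorem \ref{thm:model}. Steps 1--3 below do not use (NR), and they give the bound
\begin{equation}\label{uncond}
\ell^C\|f\|_2\|g\|_2+e^{-\ell}\|f\|_\infty\|g\|_\infty .
\end{equation}
For $|\tau|>\ell$, we use \eqref{uncond} with $|\tau|$ in place of $\ell$, together with the rapid decay of the weights in $\tau$. So we may assume that $|\tau|\le\ell$, and that $\ell$ is large in terms of $B$.

Call a term \emph{negligible} if it is $O(e^{-2\ell}\|f\|_\infty\|g\|_\infty)$. Average over grids and sum over residue classes. At the cost of a factor $R\Delta$ and a negligible term, it suffices to estimate $\sum_{I\in\DD}\Lambda_I(f,g)$. Put $\lambda=\ell^{-B_1}$ and $\sigma=\ell^{-B_2}$, with $B\ll B_1\ll B_2$. The exponents $C$ below do not depend on $B$.

\medskip\noindent\emph{Step 1: bounding the overlap.}
Split by density as in Subsection \ref{sub:density}, with $\rho_0\approx e^{-4\ell}$. By \eqref{piece}, the lowest class is negligible. There are $O(\ell)$ other classes, and we fix one of them. Restricting $h$ preserves (NR).

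Subdivide each piece with top $J$ according to the maximal $Q\in\DD$ which meet $J$ and satisfy $|Q|\le R|J|$. Keep only the scales with $R2^k\le|Q|$; the sum over $\DD$ is unchanged. The new tops, with weight $\rho$, are $O(R+\Delta)$-Carleson.

Order the tops by decreasing length. Remove each piece whose top lies in at least $\ell^{13}/\rho$ earlier tops. By \eqref{piece} and the John--Nirenberg inequality, the removed part is negligible. The remaining pieces form $O(\ell^{13}/\rho)$ \emph{families}, each with disjoint tops.

\medskip\noindent\emph{Step 2: bounding the number of frequencies.}
Apply Lemma \ref{lem:chang} to each piece $h/w$, with threshold $\sigma$ and the scales of $\DD$. For a selected $J$, let $\hat J\in\DD$ be its ancestor of length $R|J|$; for the initial member take $\hat J=Q$. These intervals are $O(RN)$-Carleson.

On each maximal $I\in\DD$ lying in more than $\ell^3RN$ of them, remove the scales $R2^k\le|I|$ from the piece. Again the removed part is negligible. For the other $I\subseteq Q$, let $\Xi(I)$ be the union of the $\Xi_J$ with $\hat J\supseteq I$.

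We have $\mathsf m\lesssim\ell$ and $\log N\lesssim_B\log\ell$, so $|\Xi(I)|N^{2\mathsf m}\le M^{1/2}$. Consider the sets of atoms
\[\Phi(I)=\{\bar u_\omega e_{\xi/2}:\xi\in\Xi(I)\},\qquad\Phi'(I)=\{\bar v_\omega e_{\xi/2}:\xi\in\Xi(I)\}.\]
We extend them by constancy below the removed intervals. Colour $r$ also by $\zeta r/2j$ modulo $1$, for each generator $\zeta$ and each $j\le2\mathsf m$. This shows that the rank of these sets, and their number of changes along a chain, are at most $D=\ell^{O_B(1)}$.

\medskip\noindent\emph{Step 3: main part and remainder.}
Call a family $(A_I)$ of Hilbert-valued linear operators \emph{$\kappa$-admissible} if
\[\sum_{I\subseteq Q}\|A_Iu\|^2\le\kappa\big(\|u\|_{L^2(Q)}^2+\eps|Q|\,\|u\|_\infty^2\big)\qquad(Q\in\DD).\]
Consider a family given by Proposition \ref{prop:factor}, with constant $\kappa$. Its weights satisfy $|\alpha_{\p,i}|^2\lesssim\kappa$, and its wave packets are tiny outside $I$. So it is $O(\kappa)$-admissible. The same holds for the union of such families over pieces with disjoint tops, if each is restricted to the intervals under its top.

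For each piece with top $Q$, expand the $\Lambda_I$ in tiles. There are three kinds.

If $I\cap Q=\emptyset$, then $|I_\p|^{-1/2}|H_\p|\lesssim\eps^2\rho\,(|I|/\dist(z_I,Q))^4$. Split this factor evenly between $f$ and $g$. Over a family of disjoint tops, this gives $\rho\eps$-admissible operators.

The unmarked tiles with $I\subseteq Q$ give $\sigma^{1/2}\rho\ell^C$-admissible operators, by Lemma \ref{lem:size}(a) and Proposition \ref{prop:factor}.

A marked tile has its large pair inside $I$, because $r_\sigma\ll R$. So $I$ was kept, and $|2\zeta_\p-\xi|\lesssim M^{1/2}2^{-k}$ for some $\xi\in\Xi(I)$. There are at most $M$ such tiles for each $I$. Factor them by Proposition \ref{prop:factor}, with constant $\rho\ell^C$. Write $\phi_{\p,i}=e_{-\xi/2}W$, and replace $W$ by
\[\widetilde W=\sum_{I'\text{ child of }I}\one_{I'}\frac1{|I'|}\int_{I'}W+\one_I\frac1{|I|}\int_{\R\setminus I}W .\]
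The difference has mean zero and $L^2$ norm $O(2^{-\Delta}M^2)$. It has total variation $O(M^2|I|^{-1/2})$, and it equals $W$ outside $I$.

Fix $\xi$ and a maximal $Q'$ with $\xi\in\Xi(Q')$. Standard almost orthogonality shows that the differences under $Q'$ satisfy Bessel's inequality for $f\one_{Q'}$ with constant $M^{-10}$. By the Carleson embedding theorem, the rest of $f$ contributes $O(M^{-10}\int_{Q'}(\M f)^2)$. The intervals $Q'$ overlap at most $M$ times. So the modified packets still have Bessel constant $\rho\ell^C$. The error terms, after rebalancing the two factors, are $\rho/M$-admissible.

Take the direct sum over pieces, and the direct integral over $\omega$ and $\zeta_0$. We obtain
\begin{equation}\label{split}
\Lambda_I(f,g)=A_If\cdot B_Ig+A_I'f\cdot B_I'g .
\end{equation}
Here $(A_I')$ and $(B_I')$ are $\sigma^{1/2}\ell^C$-admissible. The operators $A_I,B_I$ depend only on the restriction to $I$, and
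\[\sum\|A_If\|^2\le\ell^C\|f\|_2^2,\qquad\sum\|B_Ig\|^2\le\ell^C\|g\|_2^2 .\]
This proves \eqref{uncond}.

\medskip\noindent\emph{Step 4: replacing the inputs.}
Let $A_k$ be the direct sum of the $A_I$ with $|I|=R2^k$. Starting from $r=f$, go from coarse scales to fine ones and put
\[r_k=(1+\lambda^{-1}A_k^*A_k)^{-1}r_{k+\Delta},\qquad\gamma_k=\lambda^{-1}A_kr_k .\]
Then $r_{k+\Delta}=r_k+A_k^*\gamma_k$ and $\|r_{k+\Delta}\|^2\ge\|r_k\|^2+\lambda^{-1}\|A_kr_k\|^2$. Hence
\begin{equation}\label{kacz}
\sum\|A_kr_k\|^2\le\lambda\|f\|_2^2,\qquad\sum\|\gamma_k\|^2\le\lambda^{-1}\|f\|_2^2,\qquad f-r_k=\sum_{k'\ge k}A_{k'}^*\gamma_{k'} .
\end{equation}

Fix $\omega$, $\zeta_0$ and one family of disjoint tops. The corresponding parts of the functions $A_I^*\gamma_k$ form a system with atom sets $\Phi(I)$. Indeed, the dual Bessel inequality bounds the $L^2$ norm of any subsum. Applied to the packets of each $\xi$ separately, it also bounds the $\ell^2$ part of the norm. The energy is at most $\rho\ell^C$ times the corresponding part of $\sum\|\gamma_k\|^2$.

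Let $f_I$ be obtained by summing $u_I^\flat+a_I^\flat$ over the families and integrating in $\omega,\zeta_0$. Then $f_I=f-r_k$ on $I$. There are $O(\ell^{13}/\rho)$ families. So, by Cauchy--Schwarz, the square roots of the energies add up to at most $\ell^C\lambda^{-1/2}\|f\|_2$. Define $g_I$ in the same way.

We compare the two sides of \eqref{split} at $(f,g)$ and at $(f_I,g_I)$.
\begin{itemize}
\item By \eqref{kacz}, the sums of the main parts differ by at most $\ell^C\lambda^{1/2}\|f\|_2\|g\|_2$.
\item The remainder at $(f,g)$ is at most $\ell^C\sigma^{1/2}\|f\|_2\|g\|_2$, plus a negligible term.
\item For a system of energy $1$, Lemma \ref{lem:embed} applies to $q_I(u)=\|A_I'u^\flat\|$, suitably normalized. Admissibility also bounds $\|A_I'a_I^\flat\|$ directly. So the remainder at $(f_I,g_I)$ is at most $\ell^C\sigma^{1/2}\lambda^{-1}\|f\|_2\|g\|_2$.
\item By bilinearity and Proposition \ref{prop:structured}, $\sum|\Lambda_I(f_I,g_I)|\le\delta^{1/8}D^C\lambda^{-1}\|f\|_2\|g\|_2$.
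\end{itemize}
Up to a negligible term, we conclude that
\[\Big|\sum_I\Lambda_I(f,g)\Big|\le\ell^C\big(\lambda^{1/2}+\sigma^{1/2}\lambda^{-1}+\delta^{1/8}D^C\lambda^{-1}\big)\|f\|_2\|g\|_2 .\]
Choose $B_1$, then $B_2$. Since $D$ is a power of $\ell$ and $\delta=\exp(-\ell^c)$, the right side is at most $\ell^{-B-20}\|f\|_2\|g\|_2$ for large $\ell$. This absorbs the factor $R\Delta$ and the number of density classes. Theorem \ref{thm:model} follows, and with it Theorems \ref{thm:main} and \ref{thm:var}. \qed

\begin{remark}
We do not obtain exponents $p_i<2$. There the triangle inequality over resonant phases loses a power of their number $e^\ell$, which the gain $\ell^{-B}$ cannot offset. We also do not determine the best $r$ in Theorem \ref{thm:var}.
\end{remark}

\end{document}
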